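\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{exam}[theorem]{Example}
\newtheorem{constr}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\zp}{\mathcal Z_P}
\newcommand{\zq}{\mathcal Z_Q}
\newcommand{\zk}{\mathcal Z_K}
\newcommand{\kk}{\mathbf k}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\tH}{\widetilde H}
\newcommand{\tK}{\widetilde K}
\DeclareMathOperator{\far}{far}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[Cohomological rigidity and flag polytopes]{Cohomological rigidity of moment-angle manifolds\\ and combinatorics of flag polytopes}
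\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moment-angle manifolds of two simple flag polytopes, of any dimension, are diffeomorphic as soon as their graded cohomology algebras over some field are isomorphic. This solves the cohomological rigidity problem for the whole class of flag polytopes. The classification is also made explicit: the algebras are isomorphic if and only if the nerve complexes are connected by a sequence of elementary moves, called twists. As an application, all almost Pogorelov polytopes and all graph-associahedra of connected graphs are determined by the bigraded cohomology of their moment-angle manifolds, and by the cohomology ring of any quasitoric manifold over them.
\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a simple $n$-dimensional polytope with $m$ facets. Its moment-angle manifold $\zp$, which goes back to Davis and Januszkiewicz~\cite{DJ}, is a closed 2-connected smooth manifold of dimension $m+n$. Buchstaber and Panov identified $H^*(\zp)$ with the Tor-algebra of the face ring of the nerve complex $K_P$, see~\cite{TT}. The topology of $\zp$ itself is much less accessible. It is known for several families in which $\zp$ is a connected sum of products of spheres; see Bosio and Meersseman~\cite{BM} and, for recent progress, \cite{KP,MT}.

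One source of difficulty is non-formality. Baskakov~\cite{Ba} and Denham and Suciu~\cite{DS} found non-trivial triple Massey products in moment-angle manifolds, and Limonchenko~\cite{Li} and Grbi\'c and Linton~\cite{GL} found products of all orders. Buchstaber and Limonchenko~\cite{BL} showed how rich the \emph{flag} case already is: over their flag nestohedra $P^n_{Mas}$ there are non-trivial strictly defined Massey products of every order up to $n$. It is natural to ask whether such invariants can distinguish moment-angle manifolds with the same cohomology ring.

This is part of the \emph{cohomological rigidity problem}: must moment-angle manifolds with isomorphic graded, or bigraded, cohomology rings be homeomorphic or diffeomorphic? See \cite[Problem~3.3]{BEMPP} and \cite[Problem~2]{FMW2}. The parallel question for toric manifolds was recently answered in the negative by Fu, Gong, Ivanov and Li~\cite{FGIL}.

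The main positive results concern polytopes that can be recovered from the ring. Fan, Ma and Wang~\cite{FMW1} proved this for Pogorelov polytopes, that is, for flag 3-polytopes without 4-belts. Buchstaber, Erokhovets, Masuda, Panov and Park~\cite{BEMPP} built on this to prove rigidity of quasitoric manifolds and small covers over these polytopes. Erokhovets~\cite{Er} treated ideal almost Pogorelov polytopes. In higher dimensions, Fan, Ma and Wang~\cite{FMW2} treated flag spheres satisfying a separation condition on induced cycles, and Amelotte and Briggs~\cite{AB} treated products. In general, however, the ring does not determine the polytope: Bosio~\cite{Bo} found cut-and-paste operations, the puzzle moves, that preserve the moment-angle manifold.

In this paper we solve the problem for all flag polytopes. Our main result, Theorem~\ref{main}, states that \emph{for simple flag polytopes $P$ and $Q$ the following are equivalent: the graded cohomology algebras of $\zp$ and $\zq$ over some field are isomorphic; $K_P$ and $K_Q$ are connected by a sequence of twists; $\zp$ and $\zq$ are diffeomorphic.} A twist (Construction~\ref{twist}) exchanges two non-adjacent vertices on one side of the suspension over their common neighbours; it is a version of Bosio's move. For bigraded isomorphisms it is enough to assume that one of the polytopes is flag. In particular, Massey products never distinguish two moment-angle manifolds of flag polytopes that have isomorphic cohomology rings.

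The combinatorial statement resembles Whitney's 2-isomorphism theorem for graphs~\cite{Wh}. Its proof starts from the conjugacy of maximal tori, a device used by Gubeladze~\cite{Gu} for monoid rings, which lets us assume that the two multigradings of the cohomology algebra commute. We obtain bijections between missing edges and between induced cycles, as in~\cite{FMW1}. To pass from missing edges to vertices, we take the derivations induced by the coordinate circles of one manifold (cf.~\cite{LPSS}) and decompose them with respect to the multigrading of the other.

Twists are introduced in \S2. In \S3 we study how a flag sphere can be separated by suspensions. The algebraic part of the proof is in \S4, and the combinatorial classification in \S5. In \S6 we obtain diffeomorphisms by surgery and give applications. The last section contains open questions.

\section{Moment-angle complexes and twists: definitions and constructions}

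Let $K$ be a flag simplicial complex on a set $V$ of $m$ vertices. We identify a subset $I\subset V$ with the full subcomplex $K_I$, and so speak of its components and its homology. Connected sets are nonempty. We write $I+v$ and $I-v$ for adding and deleting a vertex, and $uv$ for $\{u,v\}$. Two disjoint sets are \emph{adjacent} if an edge joins them.

\begin{definition}
Let $I^\perp$ be the set of vertices adjacent to every vertex of $I$, and put $\far(u)=V\setminus(u^\perp+u)$. A \emph{missing edge} is a pair of non-adjacent vertices, and $E(I)$ is the set of missing edges contained in $I$. A \emph{hole} is an induced cycle of length at least 4. A \emph{square} is a hole of length 4.
\end{definition}

The link of a simplex $\tau$ is $\tau^\perp$. We call $K$ a \emph{flag sphere} of dimension $n-1$ if $\tau^\perp$ has the integral homology of $S^{n-1-|\tau|}$ for every simplex $\tau$, the empty one included. Its simplices with $n$ and $n-1$ vertices are \emph{facets} and \emph{ridges}. The link of a ridge is a missing edge, and the link of an $(n-3)$-simplex is a hole. The nerve complex of a simple flag $n$-polytope is a flag sphere.

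The moment-angle complex $\zk$ is a deformation retract of the open set
\[
U_K=\bigl\{z\in\C^V:\ \{v: z_v=0\}\in K\bigr\}.
\]
For a field $\kk$ put $A(K)=H^*(\zk;\kk)=H^*(U_K;\kk)$.

\begin{theorem}[{see \cite[Ch.~3,4]{TT}}]\label{coh}
The algebra $A(K)$ is the cohomology of the Koszul complex $\Lambda[u_v:v\in V]\otimes\kk[K]$, and
\[
A(K)=\bigoplus_{I\subset V}A_I,\qquad A_I=\tH^*(K_I;\kk).
\]
A class in $\tH^{q-1}(K_I)$ has degree $|I|+q$. The product $A_I\otimes A_{I'}\to A_{I\cup I'}$ is zero if $I\cap I'\neq\varnothing$; otherwise it is induced, up to sign, by the inclusion $K_{I\cup I'}\subset K_I*K_{I'}$. The projection $U_K\to U_{K_W}$ induces the inclusion of $\bigoplus_{I\subset W}A_I$.
\end{theorem}

We call $I$ the \emph{multidegree} and $q$ the \emph{level} of such a class. Both are additive under products, and classes of positive degree have positive level. The operator $\partial/\partial u_c$ induces an odd derivation $\iota_c$ of $A(K)$. On $A_I$ it is, up to sign, the restriction to $I-c$ if $c\in I$, and it is zero otherwise.

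Classes of level one are locally constant functions modulo constants. If $G$ and $F$ are disjoint, connected and not adjacent, we write $[G|F]$ for the generator of $\tH^0(G\cup F)$ given by the indicator of $G$. For a missing edge $e=ab$ put $[e]=[a|b]$; its sign will not matter.

\begin{lemma}\label{prod}
\textup{(1)} Let $y\in\tH^0(I)$. Then $[G|F]\,y\neq0$ if and only if $I$ is disjoint from $G\cup F$, and $y$ takes different values on two components of $I$ that are each adjacent to both $G$ and $F$.

\textup{(2)} Let $\tau=\{t_1,\dots,t_q\}$ be a simplex of top dimension in $I$. Then the class in $\tH^{q-1}(I)$ of the cochain dual to $\tau$ is a product of $q$ classes of level one. The first factor is the indicator of $t_1$ in $t_1+(I\cap\far(t_1))$.
\end{lemma}
\begin{proof}
(1) Up to sign, the product is the cochain with value $y(j)$ on each edge from $G$ to $j\in I$, and zero on other edges. Given two components as in the statement, it is nonzero on a loop running through $G$, the first component, $F$ and the second component. If there are no such components, we may assume that $y$ vanishes on all components adjacent to both $G$ and $F$. The cochain is then the coboundary of the function equal to $y$ on the components adjacent to $G$ and to zero elsewhere.

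(2) Let $I_j$ consist of $t_j$ and of those $x\in I\setminus\tau$ for which $t_j$ is the first vertex of $\tau$ not adjacent to $x$. These sets partition $I$, and $t_j$ is isolated in $I_j$. Multiply the indicators of the $t_j$.
\end{proof}

Thus for a flag sphere the cup-length of $A(K)$ is $n$ (cf.~\cite{FMW2}). The top degree is $m+n$, so the graded algebra determines both $m$ and $n$.

\begin{constr}\label{twist}
The \emph{sides} of a missing edge $e=ac$ are the components of $V\setminus(e\cup e^\perp)$. Let $B$ be a union of sides and $B^\circ$ the union of the others. For every $x\in B$, exchange the pairs $xa$ and $xc$ in the graph of $K$. The flag complex $\tK$ of the new graph is the \emph{twist} of $K$ along $(e,B)$. Complexes connected by twists and isomorphisms are \emph{twist equivalent}.

Call $I\subset V$ \emph{intact} if it misses at least one of $B$, $B^\circ$, $e$. Let $\pi_I$ be the identity of $V$ if $I$ misses $B$ or $e$, and the transposition of $a$ and $c$ otherwise. Then $\pi_I$ maps $K_I$ isomorphically onto a full subcomplex of $\tK$. Every missing edge is intact.
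\end{constr}

\begin{propos}\label{twistdiff}
There is a diffeomorphism $h\colon U_K\to U_{\tK}$. It commutes with complex conjugation and with the subtorus $\{t_a=t_c\}$ of $T^m$. For every intact $I$ and every $I'\subset I$, the isomorphism $\Psi=(h^*)^{-1}$ maps $A_{I'}(K)$ onto $A_{\pi_II'}(\tK)$. If $K$ is a flag sphere, then so is $\tK$.
\end{propos}
\begin{proof}
Put $p=\prod_{x\in B}|z_x|^2$ and $p^\circ=\prod_{x\in B^\circ}|z_x|^2$. These functions have no common zero on $U_K$ or on $U_{\tK}$. Let $h$ apply to $(z_a,z_c)$ the real rotation through the angle $\frac\pi2\cdot\frac{p^\circ}{p+p^\circ}$, leaving the other coordinates unchanged. The angle is $0$ where $p^\circ=0$, and $\pi/2$ where $p=0$. Where $pp^\circ\neq0$, the only condition on $(z_a,z_c)$ in either space is $(z_a,z_c)\neq0$. Hence $h$ is a diffeomorphism, and it has the stated symmetries.

The map $h$ commutes with the projection that forgets $z_a,z_c$. After forgetting the coordinates in $B$, the angle can be deformed linearly to $0$. After forgetting those in $B^\circ$, it can be deformed to $\pi/2$. The assertion on $\Psi$ now follows from Theorem~\ref{coh}.

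By the Avramov--Golod theorem~\cite{AG}, $\kk[K]$ is Gorenstein if and only if $A(K)$ satisfies Poincar\'e duality. So if $K$ is a flag sphere, $\tK$ is Gorenstein over every field. It is not a cone, and therefore it is a flag sphere, see \cite[\S3.4]{TT}.
\end{proof}

\section{Combinatorics of flag spheres: sides, necklaces and blocks}

In this section $K$ is a flag sphere with $n\ge3$. Chains have coefficients in $\kk$, and cycles are reduced. We use Alexander duality
\[
\tH^j(V\setminus I)\cong\tH_{n-2-j}(I)
\]
in $K$ and its analogue in links. It shows that a cone never separates $K$. In particular $\far(u)$ is connected. Every $v\in u^\perp$ is adjacent to $\far(u)$, since $v$ lies in a ridge contained in $u^\perp$. Applying this in a link, we get for every edge $uv$:
\begin{equation}\label{half}
u^\perp\cap\far(v)\ \text{ is connected and adjacent to every vertex of }(uv)^\perp.
\end{equation}

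\begin{lemma}\label{sides}
Let $S$ be a side of $e=uc$. Then $S$ is adjacent to both $u$ and $c$, and $S\cap\far(u)$ is a component of $\far(u)-c$. The number of sides is $1+\dim\tH_{n-3}(e^\perp)$.
\end{lemma}
\begin{proof}
If $S$ were not adjacent to $u$, the cone $e^\perp+c$ would separate $K$. Likewise $S$ contains a neighbour of $c$, and this neighbour lies in $\far(u)$. Both $e\cup e^\perp$ and $u^\perp+u+c$ have the homotopy type of the suspension of $e^\perp$. So their complements both have the stated number of components.
\end{proof}

Consider the sum of the oriented facets that meet $S$. A ridge in its boundary lies in $e\cup e^\perp$. It does not lie in $e^\perp$, for then its link would be $e$. Hence the boundary has the form $u*\mu-c*\mu$, where
\[
\mu=\mu(e,S)\ \text{ is an $(n-3)$-cycle in } e^\perp .
\]
Up to sign, $\mu$ is symmetric in $u$ and $c$, and equals the boundary of the sum of the top simplices of $u^\perp$ that miss $S$. So $\mu\neq0$ exactly when such a simplex exists. This is the case if $e$ has a second side or is the link of a ridge.

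For a cycle $\mu$, let $\mu^\perp$ be the intersection of the links of its simplices.

\begin{lemma}\label{neck}
Let $\mu\neq0$ be an $(n-3)$-cycle. Put $\Sigma=\mu^\perp$ and $M=\Sigma^\perp$, and suppose $k=|\Sigma|\ge3$. Then $\dim M=n-3$, and every $(n-3)$-cycle in $M$ is a multiple of $\mu$. Moreover, $\Sigma$ has a cyclic order in which any two consecutive vertices are joined by exactly one \emph{gap}. A gap is either an edge, or a component of $V\setminus(\Sigma\cup M)$ adjacent to these two vertices of $\Sigma$ and to no others. Every edge in $\Sigma$ and every component of $V\setminus(\Sigma\cup M)$ is a gap.
\end{lemma}
\begin{proof}
A ridge has only two vertices in its link, so $\dim M=n-3$. Let $r=\dim\tH_{n-3}(M)\ge1$. By duality, $V\setminus M$ is connected with first Betti number $r$, and $b^\perp\setminus M$ has $r+1$ components for each $b\in\Sigma$. If one of them contains $b'\in\Sigma$, then $M$ is the whole $(n-3)$-sphere $(bb')^\perp$, and the component is $\{b'\}$.

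Form a graph $\Gamma$ whose vertices are the elements of $\Sigma$ and the components $X$ of $V\setminus(\Sigma\cup M)$. Its edges are those of $\Sigma$, together with an edge from $b$ to $X$ for each component of $b^\perp\setminus M$ lying in $X$. Collapsing each $X$ gives a map $V\setminus M\to\Gamma$ that is onto on $H_1$. So $\Gamma$ is connected and $b_1(\Gamma)\le r$. Each $b\in\Sigma$ has valence $r+1$. Each $X$ is adjacent to at least two vertices of $\Sigma$, because cones do not separate. Therefore
\[
k(r-1)\le\sum(\text{valence}-2)=2b_1(\Gamma)-2\le2(r-1).
\]
Hence $r=1$ and $\Gamma$ is a cycle.
\end{proof}

\begin{definition}
A set $\Sigma$ as in Lemma~\ref{neck} is a \emph{necklace}, unless it is a path on three vertices or a square. Its vertices are \emph{beads}, and $M$ is its \emph{axis}. Gaps that are not edges are \emph{chambers}. The two beads adjacent to a chamber form its \emph{base}. The missing edges in $\Sigma$ that are not bases are \emph{diagonals}.
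\end{definition}

A necklace is a subset of a hole, and so every bead lies in a missing edge of $\Sigma$. Every vertex of $M$ lies in a missing edge of $M$, since $M$ is not a cone. If $e\in E(\Sigma)$, then $V\setminus(e\cup M)$ has two components, which we call the \emph{arcs} cut out by $e$.

\begin{lemma}\label{neckprop}
Let $\Sigma$ be a necklace with axis $M$ and cycle $\mu$.
\begin{itemize}
\item[(1)] If the axis of a necklace $\Sigma_2$ lies in $M+t$ for some $t\in\Sigma$, then $\Sigma_2=\Sigma$. This applies whenever $\Sigma_2$ contains $\Sigma$, an edge of $\Sigma$, or a diagonal of $\Sigma$. For a diagonal $e$ one has $E(e^\perp)=E(M)$.
\item[(2)] An edge $uv$ of $\Sigma$ lies in no square. If $c\in\Sigma$ is adjacent to neither $u$ nor $v$, then $uv$ lies in no cycle of the graph $\far(c)$.
\item[(3)] If $e\in E(\Sigma)$ and a side $S$ of $e$ contains a bead, then $S$ is an arc, and $\mu(e,S)$ is a nonzero multiple of $\mu$.
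\end{itemize}
\end{lemma}
\begin{proof}
(1) The axis of $\Sigma_2$ is not a cone, so it lies in $M$ and its cycle is a multiple of $\mu$. The link of an edge of $\Sigma$ is $M$. For a diagonal $e$, the set $e^\perp$ is $M$ together with at most one bead.

(2) A cycle that contains $uv$ and avoids $M=(uv)^\perp$ passes through all the beads. A square cannot contain a necklace, and a cycle in $\far(c)$ avoids both $M$ and $c$.

(3) An arc containing a bead meets $e^\perp$ only if it consists of that bead alone. So the arc in question is the side $S$. Then $\mu(e,S)$ lies in $M$, and it is nonzero because facets meeting the other arc miss $S$.
\end{proof}

\begin{definition}
A side $S$ of $e$ is \emph{beaded} if some necklace contains $e$ and meets $S$. This necklace is unique by Lemma~\ref{neckprop}(3). A side is \emph{clean} if it is not beaded and $\mu(e,S)\neq0$.
\end{definition}

Two remarks follow from the definition of a necklace. First, no vertex of a clean side $S$ is adjacent to all vertices of $\mu(e,S)$. Second, if $uv$ is an edge of $\far(c)$ lying in no triangle of $\far(c)$, then $(uv)^\perp\subset c^\perp$, and so $u,v,c$ lie in a necklace.

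A \emph{block} of a graph is a maximal connected subgraph that has an edge and no cut vertex. We call it \emph{thick} if it is not a single edge. By the second remark and Lemma~\ref{neckprop}(2), every edge of a thick block of $\far(c)$ lies in a triangle of $\far(c)$. By Lemma~\ref{sides}, the blocks of $\far(u)$ containing $c$ correspond to the sides of $uc$.

\begin{constr}\label{seeds}
Let $\beta$ be a block of $\far(u)$. For $s\in\beta$, let $S_s$ be the side of $us$ containing $\beta-s$, and put $\mu_s=\mu(us,S_s)$. We call $s$ a \emph{seed} if $\mu_s\ne0$, and call a seed clean or beaded according to the type of $S_s$.

Every $x\in\far(u)$ has a \emph{gate}: the vertex $s\in\beta$ at which all paths in $\far(u)$ from $x$ first meet $\beta$. It is the unique $s$ with $x\notin S_s$. Let $\rho$ be a ridge with link $ux$. If $s$ is the gate of $x$, then $\rho$ misses $S_s$. For any other $s\in\beta$, some vertex of $\rho$ is not adjacent to $s$; being adjacent to $x$, it lies in $S_s$. Thus each top simplex of $u^\perp$ misses exactly one $S_s$. Consequently seeds exist, $\sum_s\mu_s=0$ with suitable signs, and there are at least two seeds.

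The block is \emph{near} if all its seeds are clean, and \emph{remote} otherwise.
\end{constr}

\begin{lemma}\label{remote}
Let $s_0$ be a beaded seed of a block $\beta$ of $\far(u)$. Let $\Sigma$ be its necklace, $M$ the axis, and $t$ the bead in $S_{s_0}$ next to $s_0$. Then every $s\in\beta$ is of one of two kinds:
\begin{itemize}
\item[(a)] $s\in\{s_0,t\}$, and $S_s$ is beaded by $\Sigma$;
\item[(b)] $s$ lies in a chamber with base $ts_0$; then $(us)^\perp\subset M+t$, and $us$ has only one side and lies in no necklace.
\end{itemize}
If there is a seed of kind \textup{(b)}, then $ut$ is an edge, and there is a second seed of kind \textup{(b)}.
\end{lemma}
\begin{proof}
The block lies in $S_{s_0}+s_0$, where $t$ separates the last gap from the rest. So $\beta$ lies in that gap together with its ends. This gives (a) and the inclusion in (b). In case (b) we have $s\notin\Sigma$, so $(us)^\perp$ either is a cone with apex $t$ or carries no nonzero $(n-3)$-cycle. Lemmas~\ref{sides} and~\ref{neckprop}(1) give the rest of (b). If $\mu_s\neq0$, then $\mu_s$ involves $t$, so $ut$ is an edge and $t\notin\beta$. As $\mu_{s_0}$ does not involve $t$, the relation $\sum\mu_s=0$ requires another seed.
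\end{proof}

So a remote block belongs to a unique necklace, and a block with one clean seed has at least two.

\section{Isomorphisms of cohomology rings and missing edges}

Now let $\kk$ be algebraically closed. Let $K$ and $L$ be flag spheres with an isomorphism of graded algebras $\Phi\colon A(K)\to A(L)$. They have the same $m$ and $n$, and we assume $n\ge3$. Identifying the algebras by $\Phi$, we get one algebra $A$ with two multigradings. We call $\Phi$ \emph{adapted} if $A$ is spanned by classes that are homogeneous for both.

\begin{lemma}\label{adapt}
There is an adapted isomorphism $\Phi_1$ such that $\Phi_1(\kk x)=\Phi(\kk x)$ for every class $x$ that is already homogeneous for both multigradings.
\end{lemma}
\begin{proof}
The graded automorphisms of $A$ that preserve all these lines $\kk x$ form a linear algebraic group. The two multigradings define two tori in it. Maximal tori are conjugate~\cite[\S11]{Bor}, so some conjugate of the first torus commutes with the second. Compose $\Phi$ with the conjugating automorphism.
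\end{proof}

Assume that $\Phi$ is adapted. If $\tH^{q-1}(K_I)$ is one-dimensional, its generator $x$ has an $L$-multidegree $J(x)\subset V(L)$. We identify sets with their indicator vectors, and abbreviate $J([u|F])$ to $J(u,F)$. The classes of missing edges form a basis in degree 3, so $\varphi(e)=J([e])$ defines a bijection
\[
\varphi\colon E(K)\to E(L).
\]

\begin{lemma}\label{holes}
There is a bijection $C\mapsto C'$ from the holes of $K$ to those of $L$ with $\varphi E(C)=E(C')$.
\end{lemma}
\begin{proof}
Let $|C|=k$, let $\omega$ generate $\tH^1(C)$, and put $C'=J(\omega)$. By Lemma~\ref{prod}, each $[e]$ with $e\in E(C)$ divides $\omega$. So $C'$ contains $k(k-3)/2$ missing edges, and the $L$-level of $\omega$ is at least 2. If it were greater, then $|C'|\le k-1$, and $C'$ would have at most one edge, which is impossible. Thus $|C'|=k$ and $\omega\in\tH^1(C')$.

Choose a hole $D\subset C'$ on which $\omega$ is nonzero. A product with $[\varphi(e)]$ vanishes on any cycle missing a vertex of $\varphi(e)$. So $D$ contains every $\varphi(e)$, and $D=C'$. The inverse bijection is obtained from $\Phi^{-1}$.
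\end{proof}

The next statement produces vertices of $L$.

\begin{propos}\label{label}
For every vertex $c$ of $K$ and every thick block $\beta$ of $\far(c)$ there is a vertex $\ell(c,\beta)$ of $L$ such that
\[
J(u,F+c)=J(u,F)+\ell(c,\beta)
\]
whenever $uv$ is an edge of $\beta$, and $F\subset\far(u)-c$ is connected and adjacent to both $v$ and $c$.
\end{propos}
\begin{proof}
Write $\iota_c=\sum_\delta\theta_\delta$, where $\theta_\delta$ lowers the $L$-multidegree by $\delta\in\mathbb Z^{V(L)}$. Each $\theta_\delta$ is an odd derivation lowering the $K$-multidegree by $c$. Let $u\in\far(c)$, let $F\subset\far(u)-c$ be connected, and let $x\in\tH^0(u+F+c)$ be the indicator of $u$. Since $\iota_cx$ spans $\tH^0(u+F)$,
\[
\theta_\delta x=\kappa_\delta(u,F)\,\iota_cx
\]
for certain scalars $\kappa_\delta(u,F)$. If $F$ is adjacent to $c$, the scalar is $1$ for $\delta=J(u,F+c)-J(u,F)$, and $0$ for all other $\delta$.

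Let $y$ be the class of a second such pair $(v,G)$, with $v+G$ disjoint from $u+F$. Then $xy=0$. Applying $\iota_c$ and $\theta_\delta$ to this equation shows that $\kappa(u,F)=\kappa(v,G)$ if $x\,[v|G]\neq0$. By Lemma~\ref{prod}, this is so when
\begin{equation}\label{link}
\text{$u$ and the component of $F$ in $F+c$ are each adjacent to both $v$ and $G$.}
\end{equation}

Fix an edge $uv$ of $\beta$. Choose $a\in(uv)^\perp\cap\far(c)$, and then $b\in(uv)^\perp$ not adjacent to $a$ and distinct from it. Let $F$ be as in the statement. The connected set $\far(v)$ contains $c$ and the set $u^\perp\cap\far(v)$, which is disjoint from $F+c$. Enlarge the latter along a shortest path in $\far(v)$ to a connected set $G$ that is disjoint from $F+c$ and adjacent to it. By \eqref{half} and \eqref{link},
\[
\kappa(u,F)=\kappa(v,G)=\kappa(a,\{b\}).
\]
Hence $\delta=J(u,F+c)-J(u,F)$ depends neither on $F$ nor on the order of $u$ and $v$.

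Let $S$ be the side of $uc$ containing $\beta-u$. The set $F=S\cap\far(u)$ is an admissible choice for all edges of $\beta$ at $u$ at once. So $\delta$ depends only on $\beta$. This $F$ contains $v^\perp\cap\far(u)$, whence $[u|F][ab]\ne0$ by \eqref{half}, and $J(u,F)$ is disjoint from $\varphi(ab)$.

Since $\kappa_\delta(a,\{b\})=1$, some nonzero class of degree 4 has $L$-multidegree $\varphi(ab)+\delta$. Such a multidegree is a three-element set. So the coordinates of $\delta$ sum to 1, and they are nonnegative outside $\varphi(ab)$. They are also nonnegative outside $J(u,F)$. Therefore $\delta$ is a single vertex.
\end{proof}

\begin{propos}\label{key}
Let $S$ be a clean side of $uc$, and let $\beta$, $\beta^*$ be the corresponding blocks of $\far(u)$, $\far(c)$. Then both blocks are thick, and
\[
\varphi(uc)=\{\ell(u,\beta),\ \ell(c,\beta^*)\}.
\]
\end{propos}
\begin{proof}
By Lemma~\ref{remote}, $\beta$ has at most one beaded seed. Deleting it, if present, leaves a connected set $F$. For $f\in F$ the side $S_f$ is not beaded, so the corresponding block of $\far(f)$ is thick. Let $\lambda_f$ be its label from Proposition~\ref{label}.

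Let $s$ be a clean seed. Build $F$ from $\{s\}$ by adding one vertex $f$ at a time, keeping the set connected. Each $f$ is non-adjacent to some vertex $v$ of $\mu_s$. This $v$ is adjacent to $u$ and $s$, and so lies in $S_f$. Proposition~\ref{label} for the edge $uv$ applies at each step and gives
\[
J(u,F)=\varphi(us)+\sum_{f\in F-s}\lambda_f .
\]
Take a clean seed $s\neq c$. Then $\varphi(uc)+\lambda_s=\varphi(us)+\lambda_c$. As $\varphi(uc)\ne\varphi(us)$, it follows that $\varphi(uc)=\{w,\lambda_c\}$ and $\varphi(us)=\{w,\lambda_s\}$ for some $w$.

We have shown that $\ell(c,\beta^*)=\lambda_c$ lies in $\varphi(uc)$ for every clean side. Apply this to $uc$ and to $us$ with the roles of the two ends exchanged. We find that $\ell(u,\beta)$ lies in $\varphi(uc)\cap\varphi(us)=\{w\}$.
\end{proof}

Inside a necklace, $\varphi$ need not be induced by a map of vertices. The following is enough for our purpose.

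\begin{propos}\label{neckmap}
Let $\Sigma$ be a necklace of $K$ with axis $M$ and cycle $\mu$. Then $\Sigma'=\bigcap_{\tau\in\mu}(\tau^\perp)'$ is a necklace of $L$. If $M'$ is its axis, then $\varphi E(\Sigma)=E(\Sigma')$ and $\varphi E(M)=E(M')$. This is a bijection on necklaces. Moreover, $\varphi$ maps the bases of $\Sigma$ onto those of $\Sigma'$, and $|\Sigma'|=|\Sigma|$.
\end{propos}
\begin{proof}
\emph{Step 1: $\Sigma'$ is a necklace.} Lemma~\ref{holes} gives $E(\Sigma')=\varphi E(\Sigma)$. So $\Sigma'$ is a subset of a hole that has at least two missing edges and is not a square. Hence it is covered by its missing edges. Put $M'=(\Sigma')^\perp$; its dimension is at most $n-3$. A missing edge lies in $M$ exactly when it forms a square with every element of $E(\Sigma)$, and likewise for $M'$. So $\varphi E(M)=E(M')$.

Let $\omega$ generate $\tH^{n-3}(M)$, and let $f\in E(\Sigma)$. Then $[f]\omega\neq0$, since $f\cup M$ is a join. Suppose that $w\in J(\omega)$ is not adjacent to both ends of $\varphi(f)$. Then $[f]=\iota_wy$ for a class $y$ of degree 4 and $L$-multidegree $\varphi(f)+w$. From $y\omega=0$ we get $[f]\omega=\pm y\,\iota_w\omega$. So $y$ has a nonzero component $y_0$ whose $K$-multidegree lies in $f\cup M$. A disconnected triple in this join lies in $M$, and therefore $[f]y_0\neq0$. This is impossible, because the $L$-multidegrees of the factors overlap.

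Thus $J(\omega)\subset M'$. By Lemma~\ref{prod}(2), the $L$-level of $\omega$ is at least $n-2$. So $M'$ carries a nonzero $(n-3)$-cycle, and $\Sigma'$ is contained in a necklace. Applying the same argument to $\Phi^{-1}$ and using Lemma~\ref{neckprop}(1), we see that $\Sigma'$ is that necklace and that $\Sigma\mapsto\Sigma'$ is bijective.

\emph{Step 2: a reduction.} A necklace with $k$ beads and $j$ chambers has $k(k-3)/2+j$ missing edges. By symmetry it therefore remains to prove that $\varphi(e)$ is a base, for the base $e=uc$ of any chamber $X$. If $E(e^\perp)\neq E(M)$, then $E(\varphi(e)^\perp)\neq E(M')$, and we are done by Lemma~\ref{neckprop}(1). Otherwise a vertex of $e^\perp\setminus M$ would be a bead, and $\Sigma$ would be a path on three vertices. So we may assume that $e^\perp=M$. Then $X$ is a clean side of $e$.

\emph{Step 3: if $x\in X$ and $f\in E(x^\perp)$, then $\varphi(f)$ does not meet two chambers of $\Sigma'$.} Let $\xi=[x|\far(x)]$. For any missing edge $f_1$, we have $[f_1]\xi\neq0$ if and only if $f_1\subset x^\perp$. By Lemma~\ref{prod}(2), $\xi$ is a factor of a nonzero $n$-fold product. So its $L$-level is one, and it is a locally constant function on $J(\xi)$.

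Suppose that the ends of $\varphi(f)$ lie in different chambers. By Lemma~\ref{prod}(1), they are joined by two paths through $J(\xi)$ on which $\xi$ has different values. Both paths meet $\Sigma'\cup M'$, in vertices which must be distinct and non-adjacent. If these vertices both lie in $M'$, then $J(\xi)$ misses $\Sigma'$, and $\xi$ has nonzero product with every missing edge of $\Sigma'$. This gives $\Sigma\subset x^\perp$. If both lie in $\Sigma'$, we get $M\subset x^\perp$ in the same way. Either conclusion contradicts $x\in X$.

\emph{Step 4: $X$ determines a chamber $Y$ of $\Sigma'$.} Call a ridge $\rho$ \emph{live} if it meets $X$ and its link is not contained in $M$. The link is not $e$, because $e^\perp=M$. So its image under $\varphi$ meets a chamber $Y(\rho)$, which is unique by Step~3. If an $(n-3)$-simplex $\tau$ meets $X$, then by Step~3 the hole $(\tau^\perp)'$ meets at most one chamber. So all live ridges containing $\tau$ give the same chamber.

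Fix $x\in X$. Every facet $\sigma\ni x$ has a vertex $y\neq x$ outside $M$, and then $\sigma-y$ is live. All live ridges of $\sigma$ through $x$ give one chamber $Y(x,\sigma)$. Let $\sigma$ and $\sigma_1$ share a ridge $\rho\ni x$. If $\rho$ is live, then $Y(x,\sigma)=Y(x,\sigma_1)$. If not, then $y\in\rho$, and the live ridges $\sigma-y$ and $\sigma_1-y$ share $\rho-y$, with the same conclusion. So we get a chamber $Y(x)$ independent of $\sigma$. For an edge $xx_1$ in $X$, the link $(xx_1)^\perp$ is not contained in $M$, since $x\notin\Sigma$. So some live ridge contains $xx_1$. As $X$ is connected, $Y(x)=Y$ is constant.

\emph{Step 5: $\varphi(e)$ is the base of $Y$.} By Proposition~\ref{key} for the side $X$, write $\varphi(e)=\{\ell_u,\ell_c\}$. Suppose that one of these vertices, say $\ell_c$, is not in the base of $Y$. The block of $\far(u)$ corresponding to $X$ has a clean seed $s\in X$, and $\varphi(us)=\{\ell_u,y\}$ for some $y$. Since $us\notin E(\Sigma)$, the vertex $y$ lies in a chamber. Since $s$ is clean, some simplex $\tau$ of $\mu_s$ has a vertex not adjacent to $c$, and that vertex lies in $X$. The hole $\tau^\perp$ contains $u$ and $s$, and $\tau$ lies in a live ridge. Hence $y\in Y$.

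Choose a vertex $w\neq\ell_u$ in the base of $Y$ so that $Y$ and $\ell_c$ lie on different arcs cut out by $\ell_uw$. Twist $L$ along the missing edge $\ell_uw$ and its side containing $y$. Proposition~\ref{twistdiff} and Lemma~\ref{adapt} give an adapted isomorphism under which $uc$ goes to $\{\ell_u,\ell_c\}$ and $us$ goes to $\{w,y\}$. These sets are disjoint, contrary to Proposition~\ref{key}.
\end{proof}

\section{Cohomology rings and twist equivalence}

We keep the notation of \S4. A vertex of $K$ may receive different labels from different blocks. We first remove these discrepancies by twisting $K$. After each twist we replace $\Phi$ by $\Phi\Psi^{-1}$ and adapt it by Lemma~\ref{adapt}. This preserves the $L$-multidegrees of all classes $[G|F]$ with $G\cup F$ intact, transported as in Proposition~\ref{twistdiff}.

\begin{lemma}\label{nocross}
Consider a twist along $(e,B)$. Let $W$ be a necklace, or a missing edge with at least two sides. If $W$ meets both $B$ and $B^\circ$, then $W\cup e$ lies in a necklace of which $e$ is a diagonal.
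\end{lemma}
\begin{proof}
We have $W^\perp\subset e\cup e^\perp$ and $\tH_{n-3}(W^\perp)\ne0$. The set $W^\perp$ does not contain both ends of $e$, and it is not a cone. So $W^\perp\subset e^\perp$, and $W\cup e$ lies in a necklace. This necklace has beads in two sides of $e$, so $e$ is a diagonal by Lemma~\ref{neckprop}(3).
\end{proof}

\begin{definition}
A \emph{marking} of a necklace $\Sigma$ is a bijection $g_\Sigma\colon\Sigma\to\Sigma'$ that takes edges to edges and takes each base $e$ to $\varphi(e)$. A \emph{hinge} is a missing edge that has at least two sides and is not a diagonal of any necklace.
\end{definition}

\begin{propos}\label{normal}
After a sequence of twists of $K$, there is a map $g\colon V(K)\to V(L)$ such that:
\begin{itemize}
\item[(1)] $g$ restricts to a marking of every necklace;
\item[(2)] $g(u)=\ell(u,\beta)$ for every near block $\beta$ of $\far(u)$;
\item[(3)] $g(e)=\varphi(e)$ for every missing edge $e$ without sides.
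\end{itemize}
\end{propos}
\begin{proof}
Proposition~\ref{neckmap} applies also to an adapted form of $\Psi$. So a twist induces a bijection on necklaces that respects bases and diagonals. An intact necklace $\Sigma$ goes to $\pi_\Sigma\Sigma$, and a marking of it is transported by $\pi_\Sigma$.

\emph{Step 1: markings.} By Proposition~\ref{neckmap}, the gaps of $\Sigma$ and $\Sigma'$ correspond, the edges being matched arbitrarily. A marking exists if the cyclic orders of the gaps agree up to reversal. For three beads this is automatic. For more beads, the outer ends of two consecutive gaps form a diagonal. If the gaps are not both edges, the twist along this diagonal and the arc containing them interchanges the two gaps. So any cyclic order can be reached. By Lemmas~\ref{nocross} and~\ref{neckprop}(1), all other necklaces are intact under such a twist. Treating the necklaces in turn, we get markings for all of them, and we fix these markings.

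\emph{Step 2: hinges.} Each side $S$ of a hinge $f=xy$ defines a bijection $f\to\varphi(f)$. If $S$ is beaded, then $f$ is a base of its necklace, and we use the marking. If $S$ is clean, we use the labels of Proposition~\ref{key}. In that case choose $v\in S$ adjacent to $x$, and then $b\in f^\perp$ not adjacent to $v$. By Proposition~\ref{label} for the edge $vx$, the image of $y$ is
\begin{equation}\label{witness}
J(v,\{b,y\})-J(v,\{b\}).
\end{equation}
Call the hinge \emph{coherent} if all its sides define the same bijection.

Let $e$ be an incoherent hinge. Twist along $e$ and the union $B$ of the sides that define one of the two bijections. All necklaces are intact by Lemma~\ref{nocross}. By \eqref{witness} and the transport of markings, the bijections defined by the sides in $B$ are reversed and the others are unchanged. So $e$ becomes coherent.

We check that no incoherent hinge is created. Let $f\neq e$ be a hinge of $\tK$. By Lemma~\ref{nocross} for the inverse twist, $f$ misses $B$ or $B^\circ$. Renaming the ends of $e$ in $\tK$ interchanges these cases, so let $f$ miss $B$. Then $f$ is a missing edge of $K$, and the set $f^\perp$ is the same in both complexes. There are two cases.

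Suppose $f\subset e^\perp$. Then $e\subset f^\perp$, so the sides of $f$ are unchanged, and the transposition of $e$ fixes $f$ and its sides pointwise. Every set $\{v,x,b,y\}$ as above is intact.

Otherwise $f$ has an end $x\in B^\circ$. Then $V\setminus(f\cup f^\perp)$ contains $B$ and at least one end of $e$. Each component of $B$ is adjacent to both ends of $e$, before and after the twist. So the sides of $f$ are again unchanged as vertex sets. Every necklace containing $f$ misses $B$, and so does every set $\{v,x,b,y\}$ as above.

In both cases $f$ is a hinge of $K$, and each of its sides keeps its type and its bijection. So the number of incoherent hinges has dropped. After finitely many twists all hinges are coherent.

\emph{Step 3: the map.} For a block $\beta$ of $\far(u)$, put $g(u,\beta)=\ell(u,\beta)$ if $\beta$ is near, and $g(u,\beta)=g_\Sigma(u)$ if $\beta$ is remote with necklace $\Sigma$. Let two blocks share a vertex $c$, so that $uc$ has at least two sides. If $uc$ is a diagonal, both blocks belong to its necklace. If $uc$ is a hinge, its clean sides correspond to near blocks by Lemma~\ref{remote}, and coherence shows that the two values agree. As $\far(u)$ is connected, $g(u)=g(u,\beta)$ is well defined, and (2) holds.

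If $u$ lies in a necklace $\Sigma$, choose $us\in E(\Sigma)$. Some third bead lies outside $(us)^\perp$, so $\Sigma$ has a remote block in $\far(u)$. This gives (1). Finally, by Lemma~\ref{sides}, $\far(u)$ has no block exactly when $u$ lies in a missing edge without sides. Such missing edges are pairwise disjoint, and on them we define $g$ by (3).
\end{proof}

\begin{theorem}\label{comb}
Let $K$ and $L$ be flag spheres and let $\kk$ be a field. Then $A(K)$ and $A(L)$ are isomorphic as graded algebras if and only if $K$ and $L$ are twist equivalent.
\end{theorem}
\begin{proof}
One implication is Proposition~\ref{twistdiff}. For the other, we may extend $\kk$ to its algebraic closure. For $n\le2$ a flag sphere is determined by $m$ and $n$, so let $n\ge3$. We show that the map $g$ of Proposition~\ref{normal} is an isomorphism.

\emph{Step 1: if $\rho$ is a ridge with link $us$, then $g(u)\in\varphi(us)$, unless $ut$ is an edge of a necklace for some $t\in\rho$.} This holds if $us$ has no sides or is a base. If $us$ is a diagonal of a necklace with axis $M$, then $\rho\not\subset M$ for dimension reasons, so $\rho$ contains a bead. In all other cases $us$ has a clean side. If the corresponding block of $\far(u)$ is near, use Proposition~\ref{key}. If it is remote, Lemma~\ref{remote} gives $\rho\subset M+t$, and so $t\in\rho$.

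\emph{Step 2: if a necklace $\Sigma$ contains an edge $a_1a_2$, then $g(M)\subset M'$.} Here $M=(a_1a_2)^\perp$. For $b\in M$ choose a ridge $\rho\supset a_1a_2$ with link $bd\subset M$. If $g(b)\in\varphi(bd)$, we are done. Otherwise $bt$ is an edge of a necklace $\Sigma_2$ for some $t\in\rho$. The edges $ba_i$ lie in squares, so $t\in M$ by Lemma~\ref{neckprop}(2). The axis $(bt)^\perp$ of $\Sigma_2$ then contains $\Sigma$. Hence $\Sigma_2\subset M$, and $g(b)\in\Sigma_2'\subset M'$.

\emph{Step 3: $g$ takes every edge $ab$ to an edge.} This is known if $ab$ lies in a necklace. By Step~2 it is also known if $ab$ joins a bead to the axis in a necklace that contains an edge. Assume that neither case occurs.

Let $\tau$ be a top simplex of $(ab)^\perp$, and let $r,a,b,s$ be consecutive vertices of the hole $\tau^\perp$. Step~1 for the ridges $\tau+b$ and $\tau+a$ gives $g(a)\in\varphi(as)$ and $g(b)\in\varphi(br)$. Let $F$ be the path $\tau^\perp\setminus\{r,a,b\}$. For $f\in F-s$, the edge $ab$ lies in a thick block of $\far(f)$, since it lies in no necklace. Adding the vertices of $F$ in order, we get $\varphi(as)\subset J(a,F)$ from Proposition~\ref{label}. As $[a|F][br]\ne0$,
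\[
\varphi(as)\cap\varphi(br)=\varnothing .
\]
Thus $g(a)$ and $g(b)$ are distinct, and they lie in $(\tau^\perp)'$ for every $\tau$. Suppose that they form a missing edge $\varphi(e)$. Then $e\subset\bigcap_\tau\tau^\perp$. This intersection contains $ab$ and is not a necklace, so it is a path on three vertices or a square. Hence $e=as$ or $e=br$. But $\varphi(e)$ meets both of the disjoint sets above, a contradiction.

\emph{Step 4: if $\rho$ is a ridge with link $us$, then $g(u)\neq g(s)$.} This holds if $us$ has no sides or lies in a necklace. Otherwise take a clean side, and write $\varphi(us)=\{\ell_u,\ell_s\}$ as in Proposition~\ref{key}. Suppose $g(u)=g(s)$. Then one of the two blocks is remote, say the block $\beta$ of $\far(u)$. Use the notation $\Sigma,M,t,s_0$ of Lemma~\ref{remote}. Then $ut$ is an edge and $\rho\subset M+t$.

We claim that $\ell_u\in\Sigma'$. Let $\tau$ be a simplex of the cycle of $\Sigma$. The hole $\tau^\perp$ runs through $u,t,x,\dots,s_0$, where $x$ lies in the chamber. It contains the gate $s_\tau$ of $x$ in $\beta$. The ridge $\tau+t$ has link $ux$ and meets $S_{s_0}$. By Construction~\ref{seeds}, $s_\tau$ is a seed other than $s_0$, and so it is clean. Hence $\ell_u\in\varphi(us_\tau)\subset(\tau^\perp)'$ for all $\tau$, which proves the claim.

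Since $us\notin E(\Sigma)$, we have $\ell_s\notin\Sigma'$, whereas $g(s)=g(u)\in\Sigma'$. So the block of $\far(s)$ is remote too. Its necklace $\Sigma_2$ has an edge $st_2$ with $t_2\in\rho$, and $\ell_s\in\Sigma_2'$. In particular $\Sigma_2'\neq\Sigma'$. Consider the edge $g(s)g(t_2)=g(u)g(t_2)$ of $\Sigma_2'$. If $t_2=t$, it is also an edge of $\Sigma'$. If $t_2\in M$, it joins $\Sigma'$ to $M'$ by Step~2, and so lies in a square. Both cases contradict Lemma~\ref{neckprop}.

By Steps~3 and~4, $g$ takes facets to facets, and takes the two facets at a ridge to the two facets at its image. Any two facets of $L$ are connected through ridges, so every facet of $L$ is in the image. Since $K$ and $L$ have the same number of vertices, $g$ is an isomorphism.
\end{proof}

\section{Flag polytopes and cohomological rigidity}

Recall that $\zp$ is an intersection of quadrics $\sum_v\gamma_v|z_v|^2=\gamma$ in $\C^V$, where $\gamma_v,\gamma\in\R^{m-n}$. The map
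\begin{equation}\label{slice}
\zp\times\R^{m-n}\to U_{K_P},\qquad(z,t)\mapsto\bigl(e^{\langle\gamma_v,t\rangle}z_v\bigr)_{v\in V},
\end{equation}
is a $T^m$-equivariant diffeomorphism, see \cite[Ch.~5,6]{TT}. The intermediate spheres in a sequence of twists are not known to be polytopal, so we work with the open manifolds $U_K$.

\begin{theorem}\label{main}
For simple flag polytopes $P$ and $Q$ the following are equivalent:
\begin{itemize}
\item[(1)] $H^*(\zp;\kk)\cong H^*(\zq;\kk)$ as graded algebras, for some field $\kk$;
\item[(2)] $K_P$ and $K_Q$ are twist equivalent;
\item[(3)] $\zp$ and $\zq$ are diffeomorphic.
\end{itemize}
\end{theorem}
\begin{proof}
Clearly (3) implies (1), and (1) implies (2) by Theorem~\ref{comb}. Assume (2). We may suppose that $n\ge3$. Put $d=m-n$.

For a flag sphere $K$, the space $U_K/T^m$ has one open cell of dimension $m-|\sigma|$ for each $\sigma\in K$. Its compactly supported cochain complex is the augmented chain complex of $K$. So its one-point compactification has the integral cohomology of $S^d$. By Hopf's classification theorem there is a based map
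\[
\alpha_K\colon(U_K/T^m)^+\to S^d
\]
inducing a cohomology isomorphism. It is unique up to homotopy and a reflection of $S^d$. For $K=K_P$ it is given by the projection to $\R^d$ in \eqref{slice}.

Consider one twist, along $e=ac$. Let $G$ be the group generated by complex conjugation and the subtorus $\{t_a=t_c\}$. The diffeomorphism of Proposition~\ref{twistdiff} identifies $U_K/G$ with $U_{\tK}/G$. The proper maps from this space to $U_K/T^m$ and to $U_{\tK}/T^m$ have points and closed intervals as fibres. By the Vietoris--Begle theorem they induce isomorphisms in compactly supported cohomology. All the compactifications are semialgebraic, hence finite complexes. So Hopf's theorem shows that $\alpha_K$ and $\alpha_{\tK}$ become homotopic on $(U_K/G)^+$, up to a reflection.

Let $H$ be the trivial group if $m+n$ is even, and the diagonal circle if $m+n$ is odd. It acts freely and lies in every group $G$. The closed manifolds $N_P=\zp/H$ and $N_Q=\zq/H$ are simply connected and have even dimension at least~8. Composing the twists, we get a diffeomorphism
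\[
N_P\times\R^d\cong N_Q\times\R^d
\]
under which the two projections to $\R^d$ are homotopic, up to a reflection, as based maps of one-point compactifications.

Make the homotopy transverse to $0$. The preimage of $0$ is a compact cobordism $W\subset N_Q\times\R^d\times[0,1]$ from $N_P$ to $N_Q$ with trivial normal bundle. The projection $W\to N_Q$ is a homotopy equivalence on one end and the identity on the other. It pulls the stable tangent bundle of $N_Q$ back to that of $W$. So $W$ is a normal cobordism of odd dimension with simply connected target. There is no surgery obstruction in this case~\cite{Br}, so $W$ can be changed, relative to its boundary, into an $h$-cobordism. Hence $N_P$ and $N_Q$ are diffeomorphic.

If $H$ is a circle, then $H^2(N_P;\mathbb Z)\cong\mathbb Z$ is generated by the Euler class of $\zp\to N_P$, because $\zp$ is 2-connected. The same holds for $Q$. So the diffeomorphism lifts to the total spaces.
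\end{proof}

\begin{coro}\label{brigid}
Let $P$ be a simple flag $n$-polytope and let $Q$ be any simple polytope. Suppose that $H^*(\zp;\kk)\cong H^*(\zq;\kk)$ as bigraded algebras, or that some quasitoric manifolds over $P$ and $Q$ have isomorphic integral cohomology rings. Then $\zp$ and $\zq$ are diffeomorphic. If moreover $\tH_{n-3}(e^\perp)=0$ for all missing edges $e$ of $K_P$, then $P$ and $Q$ are combinatorially equivalent.
\end{coro}
\begin{proof}
By Choi, Panov and Suh~\cite{CPS}, an isomorphism of the cohomology rings of quasitoric manifolds yields an isomorphism of the rational bigraded Tor-algebras of their polytopes. So we may assume the first hypothesis. A complex is flag if and only if $\Tor^{-1,2j}=0$ for $j>2$. Hence $Q$ is flag, and Theorem~\ref{main} applies. Under the last assumption each missing edge has at most one side, so every twist of $K_P$ is isomorphic to $K_P$.
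\end{proof}

\begin{exam}
The last assumption of Corollary~\ref{brigid} holds in the following cases, where $n\ge3$.

(1) \emph{Almost Pogorelov polytopes}, that is, flag 3-polytopes in which every 4-belt surrounds a facet. Two non-adjacent vertices of $e^\perp$ form a square with $e$. The vertex surrounded by this square connects them in $e^\perp$.

(2) \emph{Graph-associahedra of connected graphs}, including associahedra, cyclohedra, stellahedra and permutohedra. The vertices of $K_P$ are the tubes, that is, the proper connected vertex sets of the graph. Let $e=xy$. If $x\cup y$ is a proper subset, then $e^\perp$ is a cone with apex $x\cup y$. Otherwise consider three sets: $x\cap y$, the part of $x$ that neither lies in nor is adjacent to $y$, and the similar part of $y$. The set $e^\perp$ consists of the tubes contained in one of them. It is empty, or it is a cone whose apex is any component of one of the three sets.

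(3) \emph{Polytopes whose nerve is the barycentric subdivision of the boundary of a polytope.} For incomparable faces $x,y$, the set $(xy)^\perp$ is empty, or is a cone with apex $x\wedge y$ or $x\vee y$.
\end{exam}

\section{Discussion}

By Theorem~\ref{main}, every smooth invariant of $\zp$, for $P$ flag, depends only on the isomorphism class of the cohomology ring. This covers formality and the invariants compared in~\cite{BL}: the maximal order of a non-trivial Massey product, the Lusternik--Schnirelmann category, and the lengths of the Eilenberg--Moore and Milnor spectral sequences.

The theorem does not assert that a given isomorphism of rings is induced by a diffeomorphism, or even that it respects Massey products. Our proof changes the isomorphism in Lemma~\ref{adapt}, and disregards the way it matches the diagonals of a necklace.

\begin{prob}
For a flag polytope $P$, which automorphisms of $H^*(\zp;\mathbb Z)$ are induced by diffeomorphisms?
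\end{prob}

In Corollary~\ref{brigid} the bigrading serves only to show that the second polytope is flag.

\begin{prob}
Let $P$ be a flag polytope of arbitrary dimension, and let $Q$ be a simple polytope with $H^*(\zq;\mathbb Z)\cong H^*(\zp;\mathbb Z)$ as graded rings. Must $Q$ be flag?
\end{prob}

\end{document}
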